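\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{a4wide}

\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Tg}{\mathcal T_g}
\newcommand{\Tb}{\overline{\mathcal T}_g}
\newcommand{\Mg}{\mathcal M_g}
\newcommand{\Nn}{\mathcal N}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\WP}{WP}
\DeclareMathOperator{\CAT}{CAT}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}

\title[Undecidability of holomorphic monodromy]{Undecidability of holomorphic monodromy and Weil--Petersson projections in the moduli space of curves}
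\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for $g\geq 4$ and all large $h$, no algorithm decides whether a representation $\pi_1(\Sigma_h)\to\Mod_g$ is the monodromy of a holomorphic family of curves. This gives a negative solution to an algorithmic problem posed by Farb. It follows that the existence of a complex structure on a surface bundle over a surface is undecidable. We also show that it is not determined by the profinite completion of the fundamental group. We deduce these statements from an obstruction to compact holomorphic curves in $\Mg$, obtained by projecting Teichm\"uller space towards a tree of Weil--Petersson convex sets.
\end{abstract}

\maketitle

\section{Introduction}

Let $g,h\geq2$, and let $\Mod_g$ be the mapping class group of a closed oriented surface $\Sigma_g$ of genus $g$. It acts on Teichm\"uller space $\Tg$, with quotient the moduli space $\Mg$. Every homomorphism
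\[ \rho:\pi_1(\Sigma_h)\to\Mod_g \]
is the monodromy of an oriented $\Sigma_g$-bundle $E_\rho\to\Sigma_h$, unique up to isomorphism. Complex geometry singles out the following class of homomorphisms.

We call $\rho$ \emph{holomorphic} if, for some complex structure $B$ on the oriented surface $\Sigma_h$, there is a $\rho$-equivariant holomorphic map from the universal cover $\widetilde B$ to $\Tg$. In that case $E_\rho$ is a compact complex surface. It is called a \emph{Kodaira fibration} if the map is not constant.

In his list of problems on mapping class groups, Farb \cite[the problem ``Holomorphic representations'']{Farb} asked for an algorithm, or a group-theoretic invariant, that detects whether a given $\rho$ is holomorphic. Several necessary conditions are known. The monodromy of a Kodaira fibration is irreducible \cite{Shiga,McMullen,DS}, and for fixed $g$ and $h$ it lies in one of finitely many equivalence classes \cite{Caporaso}. Infinite families of non-holomorphic bundles were constructed by Baykur \cite{Baykur}. To our knowledge, the decision problem has remained open.

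We regard $\rho$ as given by $2h$ words in a fixed finite generating set of $\Mod_g$, the images of the standard generators of $\pi_1(\Sigma_h)$. Our main result says that the requested algorithm does not exist.

\begin{theorem}[\textbf{Undecidability}]\label{theo:main}
Suppose $g\geq4$. There is an integer $h_0=h_0(g)$ such that, for each $h\geq h_0$, no algorithm decides whether a given homomorphism $\rho:\pi_1(\Sigma_h)\to\Mod_g$ is holomorphic.
\end{theorem}

\begin{remark}
In particular, no computable collection of invariants characterizes the holomorphic representations. Corollary~\ref{cor:profinite} below also rules out invariants read off from finite quotients. We make no claim about invariants of other kinds, and we do not compute $h_0$.
\end{remark}

\noindent\textbf{Examples: Stabilizations.} Holomorphic representations can be produced by a purely topological operation. The \emph{stabilization} $\rho\oplus1$ of $\rho$ is obtained by adding to $\Sigma_h$ a handle with trivial monodromy. The \emph{class} of $\rho$ is $\rho_*[\Sigma_h]\in H_2(\Mod_g;\ZZ)$. Let $\Mod_{g-1}^1<\Mod_g$ be the subgroup supported on the complement of a one-holed torus.

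\begin{proposition}\label{prop:stable}
Assume $g\geq4$. There is a class $\xi$ in the image of $H_2(\Mod^1_{g-1};\ZZ)\to H_2(\Mod_g;\ZZ)$ such that every surjective $\rho$ of class $\xi$ becomes holomorphic after any sufficiently large number of stabilizations.
\end{proposition}

\begin{remark}
Since $\mathcal M_2$ contains no compact curve, a representation into $\Mod_2$ is holomorphic exactly when its image is finite, and this is decidable. Our proof uses that a reducible subgroup carries a nonzero rational class of $\Mod_g$, which we obtain only for $g\geq4$. One genus is therefore left.
\end{remark}

\begin{question}
Does Theorem~\ref{theo:main} hold for $g=3$?
\end{question}

The construction behind Theorem~\ref{theo:main} has two applications to $4$-manifolds.

\medskip\noindent\textbf{Application 1. Complex structures on aspherical $4$-manifolds.}
Markov \cite{Markov} proved that closed $4$-manifolds cannot be classified algorithmically, using the flexibility of their fundamental groups. The manifolds $E_\rho$ are much more constrained. They are aspherical and symplectic, and their fundamental groups have solvable word problem. Nevertheless, the complex surfaces among them cannot be recognized.

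\begin{corollary}[\textbf{Complex structures}]\label{cor:complex}
Let $g\geq4$ and $h\geq h_0(g)$. There is a Kodaira fibration $X$ such that each of the following properties of $\rho:\pi_1(\Sigma_h)\to\Mod_g$ is undecidable:
\begin{enumerate}
\item $E_\rho$ admits a complex structure.
\item $E_\rho$ is homotopy equivalent to a compact complex surface.
\item $E_\rho$ is diffeomorphic to $X$.
\end{enumerate}
\end{corollary}

\noindent\textbf{Application 2. Finite quotients.}
One might try to detect a complex structure from the finite quotients of $\pi_1(E_\rho)$. See \cite{DHZ} for the analogous question about the K\"ahler property of arithmetic lattices. For surface bundles this also fails.

\begin{corollary}[\textbf{Profinite completions}]\label{cor:profinite}
Let $g\geq4$ and $h\geq h_0(g)$. There are two $\Sigma_g$-bundles $X$ and $E$ over $\Sigma_h$ such that:
\begin{enumerate}
\item $X$ is a Kodaira fibration.
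\item $E$ is not homotopy equivalent to any compact complex surface.
\item $\pi_1(X)$ and $\pi_1(E)$ have isomorphic profinite completions.
\end{enumerate}
\end{corollary}

\noindent\textbf{Paper overview.}
We reduce the membership problem for a Mihailova subgroup $P<F_2\times F_2$ to the detection of holomorphic representations. To each $x\in F_2\times F_2$ we attach a representation $\rho_x$. If $x\in P$, handle slides turn $\rho_x$ into a fixed holomorphic representation. The main work is to show that $\rho_x$ is not holomorphic if $x\notin P$.

For this we use an idea of Serv\'an \cite{Servan}, who builds on Antonakoudis--Aramayona--Souto \cite{AAS}. Holomorphic maps minimize Weil--Petersson energy in their homotopy class, while the orthogonal projection to an invariant totally geodesic submanifold lowers it. Thus the monodromy group confines the curve. De Pool--Souto \cite{DS} use a related argument with invariant convex functions. Our groups preserve no evident proper convex set, but they do preserve a tree of boundary strata joined by long geodesic segments. The key observation is that \emph{the projections to these strata can be glued to one equivariant map that does not increase area}. The glued map may stretch along the segments, so we compare areas rather than energies.

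Section~\ref{sec:prelim} collects the facts we need about the Weil--Petersson metric. Section~\ref{sec:tubes} introduces tubes and separated products, and states the obstruction, Theorem~\ref{theo:obstruction}. In Section~\ref{sec:axis} we study projections near a single pseudo-Anosov axis, and in Section~\ref{sec:tree} we glue them and prove the obstruction. Section~\ref{sec:undecidability} deduces Theorem~\ref{theo:main} and its applications. Proposition~\ref{prop:stable} is proved last, in Section~\ref{sec:stable}.

\section{Teichm\"uller space and its Weil--Petersson completion}\label{sec:prelim}

\subsection{Basic definitions}
A \emph{curve} on $\Sigma_g$ is an isotopy class of essential simple closed curves. The action of $\Mod_g$ on $\Tg$ is properly discontinuous, so point stabilizers are finite.

Let $B$ be a compact connected Riemann surface, let $\rho:\pi_1(B)\to\Mod_g$ be a homomorphism, and let $f:\widetilde B\to\Tg$ be a $\rho$-equivariant holomorphic map. If $f$ is not constant, we call the image of $\rho$ a \emph{holomorphic monodromy group}. The image of a holomorphic representation is therefore either finite or a holomorphic monodromy group. We use the following known result.

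\begin{theorem}[\cite{Shiga,McMullen}; see also {\cite[Theorem 1.2]{DS}}]\label{theo:irreducible}
A holomorphic monodromy group fixes no curve.
\end{theorem}

\subsection{Weil--Petersson metric}
Let $d$ be the Weil--Petersson distance, $\omega_{\WP}$ its K\"ahler form and $\Tb$ the metric completion of $\Tg$. The following facts can be found in \cite{Wolpert87,DW,Wolpert03}.

\begin{enumerate}
\item[(W1)] The metric on $\Tg$ is $\Mod_g$-invariant, K\"ahler and geodesically convex, and it has negative sectional curvature. The space $\Tb$ is $\CAT(0)$.
\item[(W2)] A geodesic from a point of $\Tg$ to a point $z\in\Tb$ lies in $\Tg$, except possibly for $z$.
\item[(W3)] For a curve $\alpha$, the set $V_\alpha\subset\Tb$ of nodal surfaces on which $\alpha$ is pinched is nonempty, closed, convex and disjoint from $\Tg$. Moreover $\varphi V_\alpha=V_{\varphi\alpha}$ for $\varphi\in\Mod_g$.
\item[(W4)] A pseudo-Anosov mapping class acts by translation on a complete geodesic in $\Tg$, its \emph{axis}.
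\end{enumerate}

The nearest point projection to a nonempty closed convex subset of $\Tb$ is $1$-Lipschitz. We write $\Pi_\alpha$ for the projection to $V_\alpha$. For $\lambda\in[0,1]$, let $[y,z]_\lambda$ be the point of the geodesic $[y,z]$ at distance $\lambda d(y,z)$ from $y$. Convexity of the metric \cite[II.2]{BH} gives
\begin{equation}\label{eq:convex}
d\big([y,z]_\lambda,[y',z']_{\lambda'}\big)\leq(1-\lambda)\,d(y,y')+\lambda\, d(z,z')+|\lambda-\lambda'|\,d(y',z').
\end{equation}

\medskip\noindent\textbf{Equivariant area.} Let $u:\widetilde B\to\Tg$ be locally Lipschitz and $\rho$-equivariant. Its area element and the form $u^*\omega_{\WP}$ are defined almost everywhere and descend to $B$. Let $\Area(u)$ be the integral of the area element over $B$. The next lemma is the area version of the minimizing property used in \cite[Section 4]{AAS} and \cite[Section 4]{Servan}.

\begin{lemma}\label{lemma:wirtinger}
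Let $f,u:\widetilde B\to\Tg$ be $\rho$-equivariant, with $f$ holomorphic and $u$ locally Lipschitz. Then $\Area(u)\geq\Area(f)$.
\end{lemma}
\begin{proof}
The geodesic homotopy from $f$ to $u$ is equivariant and locally Lipschitz, and it stays in $\Tg$. It pulls $\omega_{\WP}$ back to a closed form on $B\times[0,1]$. By Wirtinger's inequality and Stokes' theorem,
\[ \Area(u)\geq\int_Bu^*\omega_{\WP}=\int_Bf^*\omega_{\WP}=\Area(f).\qedhere \]
\end{proof}

\section{Tubes, sliding and separated products}\label{sec:tubes}

This section introduces the two ingredients of the representations $\rho_x$: an operation that enlarges the image of a representation without changing its class, and the subgroups that will occur as images.

\medskip\noindent\textbf{Tubes.} Let $G$ be any group. Two homomorphisms from fundamental groups of closed connected oriented surfaces to $G$ are \emph{equivalent}, written $\rho\cong\rho'$, if they differ by an orientation-preserving homeomorphism of the surfaces and a conjugation in $G$. For $G=\Mod_g$, equivalent representations have diffeomorphic total spaces, and one is holomorphic if and only if the other is.

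\begin{definition}[\textbf{Adding a tube}]
Let $\rho:\pi_1(\Sigma_h)\to G$ be given by $(a_1,b_1,\dots,a_h,b_h)$, where $\prod[a_i,b_i]=1$. For $w\in G$, define $\rho\oplus w:\pi_1(\Sigma_{h+1})\to G$ by the tuple $(a_1,b_1,\dots,a_h,b_h,w,1)$.
\end{definition}

Geometrically, represent $\rho$ by a map to $K(G,1)$ that is constant near the base point. Remove two small discs there and glue in an annulus $S^1\times[0,1]$. Map the annulus to $K(G,1)$ by projecting to $[0,1]$ and following a loop that represents $w$. Thus $\rho\oplus w$ has the same class in $H_2(G;\ZZ)$ as $\rho$, and its image is generated by $w$ and the image of $\rho$. Up to equivalence, the order in which several tubes are added does not matter. The following handle slide is standard (cf.\ \cite{Livingston,DT}).

\begin{lemma}[\textbf{Sliding}]\label{lemma:slide}
If $u$ and $u'$ lie in the image of $\rho$, then $\rho\oplus w\cong\rho\oplus uwu'$.
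\end{lemma}
\begin{proof}
Drag one foot of the tube around a loop in $\Sigma_h$ that avoids the other foot. At each moment, extend the path followed by the tube by the image of the part of the loop already traversed. This is a continuous family of closed surfaces with maps to $K(G,1)$, so its two ends are equivalent. The label of the tube is multiplied on one side by the image of the loop or by its inverse. The other foot accounts for the other side.
\end{proof}

\noindent\textbf{Separated products.} Fix a pseudo-Anosov element $c\in\Mod_g$ and three curves $\alpha_0,\alpha_1,\alpha_2$. For $j=0,1,2$, fix a torsion-free subgroup $A_j<\Mod_g$ that fixes $\alpha_j$.

\begin{definition}[\textbf{Separated product}]
For $n\geq1$, a subgroup $P<A_0$ and an element $x\in A_0$, put
\[ H_n(P,x):=\big\langle\, P,\ \ c^nA_1c^{-n},\ \ xc^nA_2c^{-n}x^{-1}\,\big\rangle<\Mod_g. \]
\end{definition}

If $x\in P$, this group contains a conjugate of $\langle A_1,A_2\rangle$, which may be all of $\Mod_g$. Our main geometric result shows that the case $x\notin P$ is very different.

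\begin{theorem}\label{theo:obstruction}
There is an integer $n$, depending only on $c$, the $\alpha_j$ and the $A_j$, with the following property. For every subgroup $P<A_0$ and every $x\in A_0\setminus P$, the group $H_n(P,x)$ contains no holomorphic monodromy group.
\end{theorem}

It is essential for our application that $n$ does not depend on $x$.

\section{The case of a single axis}\label{sec:axis}

Let $\ell:\RR\to\Tg$ be the axis of $c$, parametrized by arc length so that $c$ translates in the positive direction. Define $t,r:\Tb\to\RR$ by letting $\ell(t(y))$ be the point of $\ell$ nearest to $y$, and $r(y)$ its distance from $y$. Both functions are $1$-Lipschitz and $r$ is convex. The normal exponential map of $\ell$ is a diffeomorphism from its domain onto $\Tg$ (see the proof of \cite[Lemma 4.2]{Servan}). Hence $t$ is smooth on $\Tg$, and $r$ is smooth on $\Tg\setminus\ell$.

The quotient $\ell/\langle c\rangle$ is compact and $\Mod_g$ acts properly discontinuously. We can therefore fix $k>0$ and $0<\delta<1/2$ such that:
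\begin{enumerate}
\item[(A1)] The convex set $\Nn:=\{r\leq2\delta\}$ lies in $\Tg$, and the sectional curvature is at most $-k$ near $\Nn$. In particular, $\Nn$ is $\CAT(-k)$.
\item[(A2)] A mapping class that moves some point of $\ell$ by at most $4\delta$ has finite order.
\end{enumerate}
Put $D:=1+\pi/(k\delta)$. The first lemma is a form of the known contraction property of pseudo-Anosov axes \cite{Behrstock,BF}, in the spirit of the Gauss--Bonnet arguments of \cite{BMM}. We prove the version we need.

\begin{lemma}[\textbf{Visibility}]\label{lemma:visibility}
Let $y,z\in\Tb$ and $s\in\RR$ satisfy $t(y)\leq s-D$ and $t(z)\geq s+D$. Then $[y,z]$ contains a point at distance at most $\delta$ from $\ell(s)$.
\end{lemma}
\begin{proof}
We first show that $t$ varies by at most $\pi/(k\delta)$ along any geodesic segment in $\Tg$ on which $r\geq\delta$. Parametrize the segment by arc length, and denote derivatives along it by dots.

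At a given point of the segment, consider the perpendicular from $\ell$ to that point, parametrized by $[0,r]$. Varying the point gives a normal Jacobi field $J$ along the perpendicular, with
\[ |J(0)|=|\dot t|,\qquad \langle J'(0),J(0)\rangle=0,\qquad |J(r)|=\sqrt{1-\dot r^2},\qquad \ddot r=\langle J'(r),J(r)\rangle. \]
The second equality holds because $\ell$ is a geodesic. Suppose $J(0)\neq0$. Then $|J|$ is convex with $|J|'(0)=0$, and $|J|''\geq k|J|$ on $[0,\delta]$ by (A1). Hence $|J|'(r)\geq k\delta|J(0)|$, and
\[ \ddot r\geq k\delta\sqrt{1-\dot r^2}\;|\dot t|. \]
If $J(0)=0$, this inequality follows from the convexity of $r$. If $|\dot r|=1$ somewhere, the segment lies on a perpendicular to $\ell$ and $t$ is constant on it. Otherwise the derivative of $\arcsin\dot r$ is at least $k\delta|\dot t|$. Integrating gives the asserted bound.

Now let $y,z\in\Tg$ satisfy the hypothesis with $D-1/2$ in place of $D$, and choose $m\in[y,z]$ with $t(m)=s$. If $r(m)\geq\delta$, then by convexity $r\geq\delta$ on all of $[y,m]$ or on all of $[m,z]$. This contradicts the bound above. Thus $d(m,\ell(s))<\delta$. The lemma follows by approximating points of $\Tb$ by points of $\Tg$ and using \eqref{eq:convex}.
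\end{proof}

Next we describe the projection to a stratum, as seen from far along the axis.

\begin{lemma}[\textbf{Projection to a stratum}]\label{lemma:stratum}
Let $A<\Mod_g$ be a torsion-free subgroup that fixes a curve $\alpha$. For all sufficiently large $L$, each of the sets
\[ F^+=\{y\in\Tg:t(y)>L-1\},\qquad F^-=\{y\in\Tg:t(y)<-L+1\} \]
satisfies the following:
\begin{enumerate}
\item $aF^\pm\cap F^\pm=\emptyset$ for every nontrivial $a\in A$.
\item $\Pi_\alpha(F^\pm)$ is bounded.
\item $\Pi_\alpha$ is locally $\frac16$-Lipschitz on $F^\pm$.
\end{enumerate}
\end{lemma}
\begin{proof}
By symmetry it suffices to treat $F^+$. Write $V=V_\alpha$. The set $V$ is convex and disjoint from $\Nn$, so Lemma~\ref{lemma:visibility} shows that $|t|\leq M$ on $V$ for some $M$. Put $u(s):=d(\ell(s),V)$. Since $t$ is $1$-Lipschitz, $u(s)\geq s-M$. Let $s_0:=M+D$, and choose $s_1>s_0$ so large that $\Lambda:=u(s_1)-u(s_0)$ is positive and $\cosh(\sqrt k\Lambda)\geq7$. Assume $L-1\geq s_1+D$.

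For $y\in F^+$, let $\gamma_y$ be the unit speed geodesic from $\Pi_\alpha(y)$ to $y$. The point $\gamma_y(u)$ is at distance $u$ from $V$. It is the projection of $y$ to the closed convex set $V^u:=\{d(\cdot,V)\leq u\}$. For $i=0,1$, Lemma~\ref{lemma:visibility} shows that $\gamma_y$ passes within $\delta$ of $\ell(s_i)$. It does so at a time within $\delta$ of $u(s_i)$, and at distance at least $D-\delta>\delta$ from $y$. Thus $p_i(y):=\gamma_y(u(s_i))$ is defined, and
\begin{equation}\label{eq:close}
d\big(p_i(y),\ell(s_i)\big)\leq2\delta .
\end{equation}

\medskip\noindent\emph{Proof of item (1).} Suppose that $y$ and $ay$ both lie in $F^+$. Since $a$ preserves $V$, we have $p_0(ay)=ap_0(y)$. By \eqref{eq:close}, $a$ moves $\ell(s_0)$ by at most $4\delta$. So $a$ has finite order by (A2), and hence is trivial.

\medskip\noindent\emph{Proof of item (2).} The point $\Pi_\alpha(y)=\Pi_\alpha(p_0(y))$ is within $2\delta$ of $\Pi_\alpha(\ell(s_0))$.

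\medskip\noindent\emph{Proof of item (3).} Let $y,y'\in F^+$, and write $p_i=p_i(y)$ and $p_i'=p_i(y')$. Since projections are $1$-Lipschitz,
\[ d(\Pi_\alpha y,\Pi_\alpha y')\leq d(p_0,p_0'),\qquad d(p_1,p_1')\leq d(y,y'). \]
We may assume $p_0\neq p_0'$. By \eqref{eq:close}, the quadrilateral $p_1p_0p_0'p_1'$ lies in the $\CAT(-k)$ space $\Nn$. Its sides $[p_0,p_1]$ and $[p_0',p_1']$ have length $\Lambda$. Its angles at $p_0$ and $p_0'$ are at least $\pi/2$, because these points are the projections of $p_1$ and $p_1'$ to $V^{u(s_0)}$. Comparison with a Saccheri quadrilateral in the plane of curvature $-k$ gives
\[ \sinh\Big(\tfrac{\sqrt k}{2}\,d(p_1,p_1')\Big)\geq\cosh(\sqrt k\Lambda)\,\sinh\Big(\tfrac{\sqrt k}{2}\,d(p_0,p_0')\Big). \]
Hence $d(p_0,p_0')\leq\frac16d(y,y')$ whenever $d(y,y')$ is small enough.
\end{proof}

We now join two projections across a long piece of the axis. Fix $L$ for which Lemma~\ref{lemma:stratum} holds for all three pairs $(A_j,\alpha_j)$. For $n\geq1$, let $N$ be the translation length of $c^n$, so that $t\circ c^n=t+N$. Consider the \emph{slab}
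\[ \Omega:=\{y\in\Tg:L<t(y)<N-L\} \]
and the closed slab $\overline\Omega:=\{y\in\Tg:L\leq t(y)\leq N-L\}$.

\begin{proposition}\label{prop:slab}
If $n$ is large enough, then $N-2L>2$, and for $j=1,2$ there is a map $\Phi_j:\overline\Omega\to\Tb$ such that:
\begin{enumerate}
\item $\Phi_j=\Pi_{\alpha_0}$ where $t=L$, and $\Phi_j=\Pi_{c^n\alpha_j}$ where $t=N-L$.
\item Every point of $\overline\Omega$ has a neighborhood in $\overline\Omega$ on which
\[ d(\Phi_jy,\Phi_jy')\leq\tfrac16\,d(y,y')+2\,|t(y)-t(y')|. \]
\end{enumerate}
\end{proposition}
\begin{proof}
We have $\overline\Omega\subset F^+\cap c^nF^-$ and $\Pi_{c^n\alpha_j}=c^n\Pi_{\alpha_j}c^{-n}$. By Lemma~\ref{lemma:stratum}, both $\Pi_{\alpha_0}$ and $\Pi_{c^n\alpha_j}$ are locally $\frac16$-Lipschitz on $\overline\Omega$. Their values there are within a constant $C$ of $\ell(0)$ and $\ell(N)$ respectively, and $C$ does not depend on $n$. Take $n$ so large that $N-2L>2$ and $N+2C\leq2(N-2L)$. Define
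\[ \Phi_j(y):=\big[\Pi_{\alpha_0}(y),\Pi_{c^n\alpha_j}(y)\big]_{\lambda(y)},\qquad \lambda(y):=\frac{t(y)-L}{N-2L}. \]
Item (1) is clear, and item (2) follows from \eqref{eq:convex}.
\end{proof}

\section{Projection towards a tree of strata}\label{sec:tree}

In this section we prove Theorem~\ref{theo:obstruction}, for any $n$ as in Proposition~\ref{prop:slab}. Fix $P<A_0$ and $x\in A_0\setminus P$, and write $H=H_n(P,x)$. Put $x_1:=1$ and $x_2:=x$.

\medskip\noindent\textbf{The tree.} Let $\widehat H:=P*A_1*A_2$ be the abstract free product. It maps onto $H$ by the inclusion on $P$ and by conjugation with $x_jc^n$ on $A_j$. We let $\widehat H$ act on $\Tb$ and on curves through this map.

The Bass--Serre tree of $\widehat H$ has as vertices the cosets $\eta P$, $\eta A_1$ and $\eta A_2$. For each $\eta\in\widehat H$ and $j\in\{1,2\}$ it has one edge $e=(\eta,j)$, which joins $v=\eta P$ to $v'=\eta A_j$. Let $\varphi_e\in\Mod_g$ be the image of $\eta$, multiplied on the right by $x_j$. Define
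\[ t_e:=t\circ\varphi_e^{-1},\qquad \alpha(v):=\varphi_e\alpha_0,\qquad\alpha(v'):=\varphi_ec^n\alpha_j. \]
The curve attached to a vertex does not depend on the edge used to define it, because $P$ and $x$ fix $\alpha_0$ and $A_j$ fixes $\alpha_j$. We also define the following subsets of $\Tg$:
\[ W(v,e):=\{t_e>L\},\qquad W(v',e):=\{t_e<N-L\},\qquad \Omega_e:=\varphi_e\Omega. \]
The first two cover $\Tg$, and their intersection is $\Omega_e$. Finally, for a vertex $v$ of any type, put
\[ U_v:=\Tg\setminus\bigcup_{e\ni v}W(v,e). \]
All of these assignments are $\widehat H$-equivariant. The next lemma is a Klein--Maskit combination argument, and it is the only place where we use that $x\notin P$.

\begin{lemma}[\textbf{Tiling}]\label{lemma:tiling}
The closed sets $U_v$ and the open sets $\Omega_e$ form a partition of $\Tg$. A ball of radius $1/2$ centered in $U_v$ is contained in $U_v\cup\Omega_e$ for a single edge $e\ni v$.
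\end{lemma}
\begin{proof}
We first claim that, for a fixed vertex $v$, the sets $W(v,e)$ with $e\ni v$ are at distance at least $1$ from each other. Since $t$ is $1$-Lipschitz, it suffices to show that they remain disjoint when $L$ is replaced by $L-1$.

At the vertex $P$, the enlarged sets are $pF^+$ and $pxF^+$ for $p\in P$. The elements $p$ and $px$ of $A_0$ are all distinct, because $x\notin P$. At the vertex $A_j$, the enlarged sets are $x_jc^naF^-$ for $a\in A_j$. In both cases Lemma~\ref{lemma:stratum}(1) proves the claim. Together with $N-2L>2$, this gives the second assertion of the lemma.

Now fix $y\in\Tg$. Say that an edge $e$ \emph{points to} its endpoint $v$ if $y\notin W(v,e)$. Each edge either points to exactly one endpoint or is \emph{neutral}, which means that $y\in\Omega_e$. Call $v$ a \emph{sink} if all edges at $v$ point to $v$, which means that $y\in U_v$.

By the claim, at most one edge at any vertex fails to point to that vertex. By induction on distance in the tree, all other edges point towards any given neutral edge, and all edges point towards any given sink. So there is at most one neutral edge or sink. This shows that our sets are pairwise disjoint.

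Suppose that there is neither a neutral edge nor a sink. Then there is an infinite ray $e_1,e_2,\dots$ all of whose edges point forward. Choose a point $y_0$ in some slab $\Omega_{e_*}$. With respect to $y_0$, every edge other than $e_*$ points towards $e_*$, so all but finitely many $e_i$ point backward. For each such $i$, the function $t_{e_i}$ is at most $L$ at one of the points $y,y_0$ and at least $N-L$ at the other. Hence the segment $[y_0,y]$ meets $\Omega_{e_i}$ in a set of length at least $N-2L$. The slabs are disjoint and the segment has finite length, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:obstruction}]
Define $\Phi:\Tg\to\Tb$ by
\[ \Phi:=\Pi_{\alpha(v)}\ \text{ on }U_v,\qquad \Phi:=\varphi_e\circ\Phi_j\circ\varphi_e^{-1}\ \text{ on }\Omega_e,\quad e=(\eta,j). \]
This map is $H$-equivariant. By Proposition~\ref{prop:slab}(1), the two formulas agree on the boundaries of the slabs. So $\Phi$ is locally Lipschitz, by Lemma~\ref{lemma:tiling}.

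To return to the interior of Teichm\"uller space, put
\[ \Psi(y):=[\Phi(y),y]_{1/6}. \]
By (W2), $\Psi$ maps $\Tg$ to $\Tg$. It is $H$-equivariant and locally Lipschitz. By \eqref{eq:convex}, it agrees on each $U_v$ with a $1$-Lipschitz map defined on all of $\Tg$. By \eqref{eq:convex} and Proposition~\ref{prop:slab}(2), locally on $\Omega_e$ it satisfies
\begin{equation}\label{eq:psi}
d(\Psi y,\Psi y')\leq\tfrac13\,d(y,y')+2\,|t_e(y)-t_e(y')|.
\end{equation}

Suppose now that $B$ is a compact Riemann surface, and that $f:\widetilde B\to\Tg$ is a nonconstant holomorphic map, equivariant for a homomorphism $\rho:\pi_1(B)\to H$.

\begin{claim}\label{claim:avoid}
The image of $f$ meets no slab $\Omega_e$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:avoid}]
The map $u:=\Psi\circ f$ is $\rho$-equivariant and locally Lipschitz. We compare its area element with that of $f$. Fix a conformal metric on $B$. Since $f$ is holomorphic, $df$ multiplies all lengths at a given point by one number $\mu\geq0$, and the area element of $f$ is $\mu^2$.

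Two Lipschitz maps have the same differential at almost every point where they agree. Hence the area element of $u$ is at most $\mu^2$ almost everywhere on $f^{-1}(U_v)$.

At a point of $f^{-1}(\Omega_e)$ where $u$ is differentiable, choose an orthonormal basis $w_1,w_2$ with $d(t_e\circ f)(w_1)=0$. Since $t_e$ is $1$-Lipschitz, \eqref{eq:psi} gives
\[ \|du(w_1)\|\leq\tfrac13\mu,\qquad\|du(w_2)\|\leq\tfrac73\mu. \]
So the area element of $u$ at this point is at most $\frac79\mu^2$.

The tiling is countable, and $\mu$ vanishes only on a discrete set. If some $f^{-1}(\Omega_e)$ were nonempty, we would obtain $\Area(u)<\Area(f)$. This contradicts Lemma~\ref{lemma:wirtinger}.
\end{proof}

By Claim~\ref{claim:avoid} and Lemma~\ref{lemma:tiling}, the connected set $f(\widetilde B)$ lies in a single $U_v$. Let $\eta\in\widehat H$ map to an element of $\rho(\pi_1(B))$. Then $U_{\eta v}=\eta U_v$ also contains $f(\widetilde B)$, so $\eta v=v$. Therefore $\rho(\pi_1(B))$ fixes the curve $\alpha(v)$. This contradicts Theorem~\ref{theo:irreducible}.
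\end{proof}

\section{Undecidability}\label{section:undecidability}\label{sec:undecidability}

We now prove Theorem~\ref{theo:main} and its two corollaries, assuming Proposition~\ref{prop:stable}. Throughout this section $g\geq4$.

\medskip\noindent\textbf{Choice of subgroups.} Consider Lickorish's $3g-1$ curves, whose Dehn twists generate $\Mod_g$ \cite[Chapter 4]{FM}. Let $T_1$ and $T_2$ be the disjoint one-holed tori filled by the two curves of the first handle and the two curves of the last handle, respectively.

For $j=1,2$, let $A_j$ be the subgroup supported on the complement of $T_j$, and let $\alpha_j:=\partial T_j$. Each $A_j$ is a conjugate of $\Mod_{g-1}^1$, so it is finitely generated and torsion-free. Every Lickorish curve is disjoint from $T_1$ or from $T_2$. Hence
\[ \langle A_1,A_2\rangle=\Mod_g. \]

The squares of the twists about the two curves in $T_j$ generate a free group $F_2$ of rank two. These two free groups commute and have trivial center, so together they generate a subgroup $A_0\cong F_2\times F_2$. It fixes $\alpha_0:=\alpha_1$. By Mihailova's theorem \cite{Mihailova} (see also \cite[IV.4]{LS}), there is a finitely generated subgroup $P<A_0$ such that no algorithm decides whether a given element of $A_0$ lies in $P$.

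Fix a pseudo-Anosov element $c$ and an integer $n$ as in Theorem~\ref{theo:obstruction}. Choose finite generating sets
\[ P=\langle p_1,\dots,p_m\rangle,\qquad c^nA_1c^{-n}=\langle y_1,\dots,y_q\rangle,\qquad c^nA_2c^{-n}=\langle z_1,\dots,z_q\rangle. \]

\medskip\noindent\textbf{The representations.} Every class in the second homology of a group is represented by a map from a closed connected oriented surface. Moreover, conjugation acts trivially on $H_2(\Mod_g;\ZZ)$. So there is a surface group representation $R$ with image in $c^nA_1c^{-n}$ whose class is the class $\xi$ of Proposition~\ref{prop:stable}. For $x\in A_0$, define
\[ \rho_x:=R\oplus p_1\oplus\dots\oplus p_m\oplus y_1\oplus\dots\oplus y_q\oplus xz_1x^{-1}\oplus\dots\oplus xz_qx^{-1}\oplus1\oplus\dots\oplus1, \]
where the number of trivial tubes is chosen to make the genus equal to $h$. The class of $\rho_x$ is $\xi$, and its image is $H_n(P,x)$. All the data other than $x$ are fixed, so $\rho_x$ can be computed from a word representing $x$.

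\begin{theorem}\label{theo:reduction}
There is an integer $h_0$ such that the following hold for all $h\geq h_0$:
\begin{enumerate}
\item The representation $\rho_1$ is surjective and holomorphic.
\item If $x\in P$, then $\rho_x\cong\rho_1$.
\item If $x\notin P$, then $\rho_x$ is not holomorphic, and $E_{\rho_x}$ is not homotopy equivalent to a compact complex surface.
\end{enumerate}
\end{theorem}
\begin{proof}
\emph{Proof of item (1).} The image of $\rho_1$ contains $c^n\langle A_1,A_2\rangle c^{-n}=\Mod_g$, even before the trivial tubes are added. Proposition~\ref{prop:stable} therefore provides $h_0$.

\medskip\noindent\emph{Proof of item (2).} If $x\in P$, then $x$ lies in the subgroup generated by the labels $p_1,\dots,p_m$. By Lemma~\ref{lemma:slide}, we can replace the labels $xz_ix^{-1}$ by $z_i$, one at a time.

\medskip\noindent\emph{Proof of item (3).} The image $H_n(P,x)$ is infinite. By Theorem~\ref{theo:obstruction} it is not a holomorphic monodromy group, so $\rho_x$ is not holomorphic.

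For the second statement we use a theorem of Kapovich, Hillman and Kotschick (see \cite{Kotschick,Hillman}). It says that if $Y$ is an aspherical compact complex surface with an exact sequence
\[ 1\to\pi_1(\Sigma_g)\to\pi_1(Y)\to\pi_1(\Sigma_h)\to1,\qquad g,h\geq2, \]
then the sequence is induced by a holomorphic submersion from $Y$ onto a curve of genus $h$.

If $Y$ were homotopy equivalent to $E_{\rho_x}$, the monodromy group of this submersion would be conjugate to $H_n(P,x)$ in the extended mapping class group. Replacing $Y$ by its complex conjugate if necessary, we may assume that it is conjugate in $\Mod_g$. Then $H_n(P,x)$ would be a holomorphic monodromy group, again contradicting Theorem~\ref{theo:obstruction}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main} and Corollary~\ref{cor:complex}]
Let $X:=E_{\rho_1}$, which is a Kodaira fibration by Theorem~\ref{theo:reduction}(1). By Theorem~\ref{theo:reduction}, the representation $\rho_x$ is holomorphic if and only if $x\in P$. The same is true of each of the three properties in Corollary~\ref{cor:complex}. An algorithm for any of them would decide membership in $P$.
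\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:profinite}]
A finitely generated subgroup of a finitely presented group has solvable membership problem if it is closed in the profinite topology: one enumerates simultaneously the elements of the subgroup and the finite quotients of the group. So there is an element $x\in A_0\setminus P$ in the profinite closure of $P$. Put $X:=E_{\rho_1}$ and $E:=E_{\rho_x}$. Items (1) and (2) follow from Theorem~\ref{theo:reduction}.

Write $\widehat\pi_g$ for the profinite completion of $\pi_1(\Sigma_g)$. This group has trivial center, and for every $\rho$ the sequence
\[ 1\to\widehat\pi_g\to\widehat{\pi_1(E_\rho)}\to\widehat\pi_h\to1 \]
is exact \cite{Anderson}. The extension is therefore determined by its outer action $\widehat\rho:\widehat\pi_h\to\Out(\widehat\pi_g)$, which is the continuous extension of $\rho$. The groups $\Aut(\widehat\pi_h)$ and $\Out(\widehat\pi_g)$ are profinite.

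Let $K$ be an open normal subgroup of $\Out(\widehat\pi_g)$. In the finite quotient by $K$, the image of $x$ lies in the image of $P$. Lemma~\ref{lemma:slide}, applied to this quotient, shows that $\rho_x$ and $\rho_1$ are equivalent modulo $K$. Hence the closed set
\[ Z_K:=\big\{(\theta,a)\in\Aut(\widehat\pi_h)\times\Out(\widehat\pi_g)\ :\ a\,(\widehat\rho_x\circ\theta)\,a^{-1}\equiv\widehat\rho_1\bmod K\big\} \]
is nonempty. Since $Z_{K\cap K'}\subset Z_K\cap Z_{K'}$, compactness gives a pair $(\theta,a)$ that lies in every $Z_K$. This pair identifies the two outer actions, and item (3) follows.
\end{proof}

\begin{remark}
A finite index subgroup of $\Mod_g$ contains the monodromy group of a finite cover of $X$. So $H_n(P,x)$ has infinite index if $x\notin P$, while it equals $\Mod_g$ if $x\in P$. Thus, for $g\geq4$, no algorithm decides whether a finite set generates $\Mod_g$, or whether it generates a subgroup of finite index.
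\end{remark}

\section{Stabilized representations are holomorphic}\label{sec:stable}

It remains to prove Proposition~\ref{prop:stable}. We construct a holomorphic representation whose class comes from $\Mod_{g-1}^1$ and all of whose stabilizations are holomorphic. We then apply the stable classification of surjective representations.

\subsection{Complete curves}
The existence of compact curves in $\Mg$ is classical. We also need control of their monodromy.

\begin{lemma}\label{lemma:complete}
For $g\geq4$ there is a surjective holomorphic representation $\rho_0:\pi_1(B_0)\to\Mod_g$.
\end{lemma}
\begin{proof}
Let $\Mg^\circ\subset\Mg$ be the smooth open subvariety of curves without automorphisms. Its preimage in $\Tg$ is connected, and $\Mod_g$ acts freely on it. Hence the monodromy $\pi_1(\Mg^\circ)\to\Mod_g$ is surjective.

The Satake compactification of $\Mg$ is projective, and its boundary has codimension at least $2$. The locus of curves with automorphisms has codimension $g-2\geq2$ (see \cite[Chapter 2]{HM} for both facts). So a general linear section $B_0$ of dimension one is a smooth compact curve contained in $\Mg^\circ$. By the Lefschetz theorem for smooth quasi-projective varieties \cite[Part II]{GM}, $B_0$ is connected and $\pi_1(B_0)\to\pi_1(\Mg^\circ)$ is surjective.
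\end{proof}

\begin{lemma}\label{lemma:homology}
For $g\geq4$, the map $H_2(\Mod_{g-1}^1;\ZZ)\to H_2(\Mod_g;\ZZ)$ has finite cokernel.
\end{lemma}
\begin{proof}
The target is finitely generated of rank one \cite{Harer,KS}. It therefore suffices to show that Meyer's signature class $\sigma_g\in H^2(\Mod_g;\QQ)$ restricts nontrivially to $\Mod_{g-1}^1$. By additivity of the signature, this restriction is the pullback of $\sigma_{g-1}$. That class is nonzero because $g-1\geq3$ \cite{Meyer}.

The pullback goes through the once-marked mapping class group:
\[ \Mod^1_{g-1}\to\Mod_{g-1,1}\xrightarrow{\ p\ }\Mod_{g-1}. \]
Let $\varepsilon\in H^2(\Mod_{g-1,1};\QQ)$ be the vertical Euler class. Integrating $\varepsilon\cup p^*\sigma_{g-1}$ over the fiber gives $(4-2g)\sigma_{g-1}$, so $p^*\sigma_{g-1}\neq0$. The first map above is a central extension by $\ZZ$ with Euler class $\pm\varepsilon$. By the Gysin sequence, the classes in $H^2$ that it kills are the multiples of $\varepsilon$. The class $p^*\sigma_{g-1}$ vanishes on the fiber and $\varepsilon$ does not, so $p^*\sigma_{g-1}$ is not such a multiple.
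\end{proof}

\subsection{Branched covers and cobordisms}
Choose $\nu\geq2$ such that $\xi:=\nu\cdot(\rho_0)_*[B_0]$ lies in the image of $H_2(\Mod^1_{g-1};\ZZ)$. This is possible by Lemma~\ref{lemma:homology}. Let $B'\to B_0$ be a cyclic cover of degree $\nu$ that is totally ramified over two points. It is surjective on fundamental groups. So the pullback $\rho'$ of $\rho_0$ to $B'$ is surjective and holomorphic, and its class is $\xi$.

\begin{lemma}\label{lemma:branched}
Every iterated stabilization $\rho'\oplus1\oplus\dots\oplus1$ is holomorphic.
\end{lemma}
\begin{proof}
Choose a short arc in $B_0$ away from the branch points. Cut $B'$ along two of its lifts and reglue them crosswise. The result is a branched cover of $B_0$ with two new branch points, so the pullback of $\rho_0$ to it is holomorphic.

Topologically, we have joined two sheets over a small disc by a tube. The new representation is therefore equivalent to $\rho'\oplus w$ for some $w\in\Mod_g$. Since $\rho'$ is surjective, Lemma~\ref{lemma:slide} gives $\rho'\oplus w\cong\rho'\oplus1$. The construction can be repeated any number of times.
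\end{proof}

The last ingredient is due to Livingston \cite{Livingston} and Zimmermann \cite{Zimmermann}; see also \cite[Section 6]{DT}. It is often stated for finite groups, so we recall the argument.

\begin{lemma}\label{lemma:cobordism}
Let $G$ be any group. Two surjective surface group representations to $G$ with the same class in $H_2(G;\ZZ)$ become equivalent after each is stabilized a suitable number of times.
\end{lemma}
\begin{proof}
The second oriented bordism group of $K(G,1)$ is $H_2(G;\ZZ)$. So the two maps to $K(G,1)$ extend over a connected oriented $3$-dimensional cobordism. Give it a handle decomposition with only $1$-handles and $2$-handles, with the $1$-handles attached first. The surface between the two families of handles is obtained from either end by adding tubes. By surjectivity and Lemma~\ref{lemma:slide}, all of these tubes can be given the trivial label.
\end{proof}

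\begin{proof}[Proof of Proposition~\ref{prop:stable}]
Let $\rho$ be surjective of class $\xi$. By Lemma~\ref{lemma:cobordism}, some iterated stabilization of $\rho$ is equivalent to an iterated stabilization of $\rho'$. The same then holds for every further stabilization of $\rho$. All of these are holomorphic, by Lemma~\ref{lemma:branched}.
\end{proof}

\end{document}
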